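\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\J}{\mathbf J}
\newcommand{\E}{\mathbf E}
\newcommand{\A}{\mathsf A}
\newcommand{\D}{\mathsf D}
\newcommand{\Sol}{\mathsf S}
\newcommand{\cF}{\mathbf c_{\F}}
\newcommand{\ui}{u^{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\N}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1 step:}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Measure vorticity in finitely connected domains]{Measure vorticity and decay of the palinstrophy for the 2D Navier--Stokes equations in finitely connected domains}
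\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the planar Navier--Stokes (NS) equations with no-slip boundary conditions in a finitely connected domain, bounded or not, with no assumption on the regularity of the boundary. We prove global existence and uniqueness when the initial vorticity is an arbitrary finite measure plus the curl of an arbitrary field of finite energy. The point vortices may be large and may accumulate at the boundary. Uniqueness holds among all solutions such that $\|u(t)-u(1)\|_{L^2}=o(|\log t|)$ as $t\to0$, and every solution whose vorticity is bounded in $L^1$ belongs to this class. In a bounded domain we prove that the palinstrophy decays at the optimal exponential rate, with a constant controlled by the total variation of the initial vorticity. In an exterior domain we prove that the Oseen vortex attracts all its perturbations of finite energy, whatever its circulation.
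\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the whole plane, the Cauchy problem for the NS equations is well understood when the initial vorticity is a finite measure. Solutions were constructed by Cottet \cite{Co} and by Giga, Miyakawa and Osada \cite{GMO}. Gallay and Wayne \cite{GW} showed that a Dirac mass of any size generates only the Oseen vortex, and Gallagher and Gallay \cite{GG} proved uniqueness for every finite measure. These works use the maximum principle for the vorticity. This tool is lost in the presence of a no-slip wall, because the wall creates vorticity.

For bounded multiply connected domains, Lequeurre and Munnier \cite{LM} built a scale of Hilbert spaces $V_k$ adapted to the vorticity equation. The space $V_{-1}$ corresponds to velocities of finite energy, and the norm of $V_1$ controls the palinstrophy $\|\nabla\omega\|_{L^2}^2$. Their main theorem \cite[Section~8]{LM} states that, if the boundary is of class $\mathcal C^{3,1}$ and $\omega^{\rm i}\in V_1$, there is a unique global solution and
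\begin{equation}\label{eq:LM}
\|\omega(t)\|_{V_1}\leqslant \mathbf c\, e^{-\frac12\nu\lambda_\F t}.
\end{equation}
Here $\nu$ is the viscosity, $\lambda_\F$ is the lowest Stokes eigenvalue of the domain $\F$, and $\mathbf c$ depends on $\|\omega^{\rm i}\|_{V_1}$. For smooth boundaries and data of finite energy, the rate $e^{-\nu\lambda_\F t}$ follows from the asymptotic theory of Foias and Saut \cite{FS}. A point vortex has infinite energy and is not covered by these results.

Miyakawa and Yamada \cite{MY} considered measures in a bounded domain, but with the condition $\omega=0$ on the boundary. For the no-slip condition, perturbative methods apply when the singular part of the velocity is small; see Kozono and Yamazaki \cite{KY} and, for measures with small atomic part in the half-plane, Abe \cite{Abe}. One point vortex of any size in the half-plane was treated by Dalibard and Gallay \cite{DG} and by Wang, Yue and Zhang \cite{WYZ}. Very recently, Tan, Wang and Wu \cite{TWW} proved well-posedness in the half-plane for every finite measure, with bounds that depend only on its total variation. The half-plane results rest on explicit formulas for the Stokes problem. Whether they extend to other domains is asked in \cite[Section~1.5]{DG}. To our knowledge this was open even for one large vortex placed off the center of a disk.

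Large vortices also raise a question at large times. In an exterior domain, convergence to the Oseen vortex was proved by Iftimie, Karch and Lacave \cite{IKL} and by Gallay and Maekawa \cite{GM} under a smallness condition on the circulation at infinity.

The aim of this paper is to prove existence and uniqueness for all finite measures in all finitely connected domains, and to establish the sharp form of \eqref{eq:LM} for these solutions. The same method removes the smallness condition in exterior domains.

\section{General settings}

The fluid occupies a connected open set $\F\subset\R^2$ whose complement is a disjoint union
$$\R^2\setminus\F=K_0\cup K_1\cup\dots\cup K_N,\qquad N\geqslant0.$$
The holes $K_1,\dots,K_N$ are compact, connected and not reduced to a point. The closed set $K_0$ is either empty or has only unbounded connected components. Nothing else is assumed. Thus $\F$ may be a bounded domain with slits or with a fractal boundary, an exterior domain, a channel, the half-plane or the plane. We take $\nu=1$; the general case is obtained by replacing $u(t,x)$ with $\nu u(\nu t,x)$.

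Fields on $\F$ are extended by zero. We write $\|\cdot\|_p$ and $\|\cdot\|_{2,\infty}$ for the norms of $L^p(\R^2)$ and $L^{2,\infty}(\R^2)$, $\|\cdot\|=\|\cdot\|_2$, and $(\cdot,\cdot)$ for the $L^2$ pairing. We set $x^\perp=(-x_2,x_1)$ and $\omega=\curl u=\nabla^\perp\cdot u$. The constants $\cF$ depend only on $\F$. The constants $C$ are absolute in Propositions~\ref{prop:split} and~\ref{prop:apriori} and in Section~\ref{sec:bounded}. Elsewhere they may depend on the objects that are held fixed.

\subsection{The NS system with a measure as initial vorticity}

Let $\V$ be the space of smooth divergence-free fields with compact support in $\F$. Let $\J_0$ and $\J_1$ be its closures in $L^2$ and $H^1$, and let $\J_{-1}$ be the dual of $\J_1$. The Stokes operator $\A$ is the nonnegative self-adjoint operator in $\J_0$ associated with the form $(\nabla u,\nabla\phi)$ on $\J_1$.

In an unbounded domain the energy may be infinite at all times. We therefore introduce the space $\E$ of the fields $b\in L^{2,\infty}$ with $\nabla b\in L^2$ that are limits in $H^1_{\rm loc}(\R^2)$ of elements of $\V$. Its norm is $\|b\|_{2,\infty}+\|\nabla b\|$. If $\F$ is bounded, then $\E=\J_1$.

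Every $\phi\in\V$ is equal to $\nabla^\perp\psi_\phi$ for a unique $\psi_\phi\in\mathcal C_c^\infty(\R^2)$. This function is equal to a constant $c_k(\phi)$ near $K_k$, and $c_0(\phi)=0$. Since $(u,\phi)=-\int\psi_\phi\curl u\dd x$, a finite signed measure $\mu$ on $\F$ and a field $h\in\J_0$ define an initial datum $\ui=\mu+h$ by
\begin{equation}\label{eq:data}
\langle\ui,\phi\rangle=-\int_\F\psi_\phi\dd\mu+(h,\phi)\qquad\text{for all }\phi\in\V.
\end{equation}
The field $h$ can be used to prescribe the circulations around the holes. In the notation of \cite{LM}, the initial vorticity is the sum of a finite measure and an element of $V_{-1}$.

\begin{definition}
A \emph{solution} with datum $\ui$ is a field $u=b+z$, where $b\in\E$ and $z\in\mathcal C((0,\infty);\J_0)\cap L^2_{\rm loc}((0,\infty);\J_1)$, such that for every $\phi\in\V$
\begin{equation}\label{eq:NS}
\ddt(u,\phi)+(\nabla u,\nabla\phi)=(u\otimes u,\nabla\phi)\quad\text{on }(0,\infty),\qquad\lim_{t\to0}(u(t),\phi)=\langle\ui,\phi\rangle.
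\end{equation}
It is \emph{admissible} if $\|u(t)-u(1)\|=o(|\log t|)$ as $t\to0$.
\end{definition}

In a bounded domain, a solution is simply a Leray solution on every interval $[s,\infty)$, $s>0$, that attains $\ui$ weakly. It is admissible if its kinetic energy is $o(\log^2t)$.

\subsection{Main results}

We set $M=1+|\mu|(\F)+\|h\|$.

\begin{theorem}\label{th:main}
For every datum \eqref{eq:data} there is a unique admissible solution $u$. It has the following properties.
\begin{enumerate}
\item Let $a$ be the Stokes flow with the same datum (see Section~\ref{sec:stokes}) and let $v=u-a$. Then
\begin{equation}\label{eq:main}
\|v(t)\|^2+\int_{t/2}^t\|\nabla v\|^2\dd s\leqslant\cF M^4\qquad\text{for }0<t\leqslant t_*=\frac1{\cF M^4},
\end{equation}
and the left-hand side tends to $0$ with $t$.
\item Let $\ui_n=\mu_n+h_n$, with $|\mu_n|(\F)+\|h_n\|$ bounded, converge to $\ui$ on every $\phi\in\V$. Then the corresponding admissible solutions converge to $u$ in $L^2_{\rm loc}((0,\infty)\times\R^2)$.
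\item Let $\tilde u$ be any solution with datum $\ui$. If there are times $t_n\to0$ such that $\tilde u(t_n)\in\E$ and $\|\curl\tilde u(t_n)\|_1$ is bounded, then $\tilde u=u$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:decay}
Let $\F$ be bounded. The solution of Theorem~\ref{th:main} satisfies, for all $t>0$,
\begin{equation}\label{eq:decay}
\|\omega(t)\|\leqslant e^{\cF M^4}(1+t^{-1/2})e^{-\lambda_\F t},\qquad
\|\A u(t)\|\leqslant e^{\cF M^4}(1+t^{-1})e^{-\lambda_\F t}.
\end{equation}
If the boundary is of class $\mathcal C^{1,1}$, the second bound also holds for $\|\nabla\omega(t)\|_{L^2(\F)}$. In no bounded domain can $\lambda_\F$ be replaced by a larger number.
\end{theorem}

In the setting of \cite{LM} one has $\|\omega\|_{V_1}=\|\A u\|$. Hence \eqref{eq:decay} doubles the rate in \eqref{eq:LM}, needs no regularity of the boundary, and holds with $M=1+\|\omega^{\rm i}\|_{L^1}$.

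We denote the vorticity and the velocity of the Oseen vortex by
$$G(t,x)=\frac1{4\pi t}e^{-|x|^2/4t},\qquad U(t,x)=\frac{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4t}\big).$$

\begin{theorem}\label{th:exterior}
Let $K_0$ be empty, and let $\chi\in\mathcal C_c^\infty(\R^2)$ be radial and equal to $1$ on an open disk centered at $0$ that contains the holes. For every $\alpha\in\R$ and $h\in\J_0$, the admissible solution with initial velocity $\alpha(1-\chi)U(1)+h$ satisfies
$$\lim_{t\to\infty}\|u(t)-\alpha(1-\chi)U(1+t)\|=0.$$
\end{theorem}

\begin{rem}
Some restriction near $t=0$ is needed for uniqueness. In the unit disk, let $\phi_j$ be the normalized rotation-invariant Stokes eigenfunctions, $\lambda_j$ their eigenvalues, and $\kappa_j$ the boundary value of $\curl\phi_j$. The field $u=\sum_j\kappa_je^{-\lambda_jt}\phi_j$ is nonzero, and it solves the NS equations for $t>0$ because $(u\cdot\nabla)u$ is a gradient. Let $\phi\in\V$. Its rotational average belongs to $\V$, so its eigenfunction expansion converges in $\mathcal C^1$. Thus $(u(t),\phi)$ tends to the boundary value of the curl of this average, which is $0$. So $u$ is a solution with datum $0$.
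\end{rem}

\subsection{Some leading ideas}

The first task is to bound the Stokes flow without any kernel estimate. For $r>0$, we sweep $\mu$ onto the set of points at distance at most $r$ from the boundary, using harmonic measure. This does not increase the total variation, and it produces a Biot--Savart field that vanishes near the boundary. Taking $r$ of order $\sqrt t$ gives $\|\nabla a(t)\|\leqslant\cF Mt^{-1/2}$.

The second task is to bound $v=u-a$, although $\|a\|_4^4$ is not integrable at $t=0$. The nonlinear term moves energy to large scales only at a limited speed. So, as long as $v$ is large, a definite amount of energy is dissipated, and the $L^2$ norm of the flow falls at least linearly in $\log t$. Read backward in time, this contradicts admissibility. The argument is in the spirit of Fourier splitting \cite{Sch}. Its mechanism, a comparison of upper and lower bounds for the dissipation after subtracting a later value of the Stokes flow, appears in the half-plane in \cite{TWW}. Our version holds in any domain, gives a polynomial bound, and applies directly to the admissible class.

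For uniqueness, as in \cite{GG}, only the neighborhoods of the atoms escape perturbation theory. We rescale around each atom and apply a Liouville theorem in the plane, which we deduce from \cite{GW}. Rescaling is also used in \cite{TWW}, both at the atoms and at the wall. Here an energy argument makes any analysis at the wall unnecessary.

\subsection{Organization of the paper}

Section~\ref{sec:operator} contains the decomposition of the initial datum, and Section~\ref{sec:stokes} the estimates of the Stokes flow. Theorem~\ref{th:main} is proved in Section~\ref{sec:NS}, and Theorems~\ref{th:decay} and~\ref{th:exterior} in Section~\ref{sec:large}. Section~\ref{sec:conclude} lists what remains open. The Liouville theorem is proved in Appendix~\ref{app}.

\section{Stokes operator}\label{sec:operator}

\subsection{Function spaces}

We use Ladyzhenskaya's inequality in the form (see \cite{MRR})
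\begin{equation}\label{eq:lady}
\|b\|_4^2\leqslant C\|b\|_{2,\infty}\|\nabla b\|.
\end{equation}
In particular $\E\subset L^4$. By Mazur's lemma, every bounded sequence in $\E$ has a subsequence that converges weakly in $H^1_{\rm loc}$ to an element of $\E$.

Suppose that a smooth function $\theta$ has a zero on every circle $|x-x_0|=s$ with $r<s<2r$. The Poincar\'e inequality on each circle gives
\begin{equation}\label{eq:poinc}
\|\theta\|_{L^2(Z)}\leqslant Cr\|\nabla\theta\|_{L^2(Z)}
\end{equation}
for the annulus $Z=\{r<|x-x_0|<2r\}$. By the Poincar\'e--Wirtinger inequality, \eqref{eq:poinc} then holds for $Z=B(x_0,2r)$ as well.

Fix $r_0\in(0,1]$ such that every hole has diameter greater than $4r_0$. If $x_0\in K_k$ and $r\leqslant r_0$, all the circles above meet $K_k$. Applying \eqref{eq:poinc} to $\nabla\psi_\phi$ and to $\psi_\phi-c_k(\phi)$, and using $H^2\subset L^\infty$, we get
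\begin{equation}\label{eq:near}
|\psi_\phi-c_k(\phi)|\leqslant Cr\|\nabla\phi\|\quad\text{on }B(x_0,2r),\qquad\phi\in\V,\quad 0\leqslant k\leqslant N.
\end{equation}

\begin{lemma}\label{lem:E}
If $b\in\E$ satisfies $|(b,\phi)|\leqslant C\|\phi\|_{H^1}$ for all $\phi\in\V$, then $b\in\J_1$.
\end{lemma}

\begin{proof}
Let $b_n\in\V$ tend to $b$ in $H^1_{\rm loc}$, and let $\psi_n$ be the stream function of $b_n$. Take $R\geqslant1$ so large that $B_R=B(0,R)$ contains the holes, and meets $K_0$ if $K_0\neq\emptyset$. Set $Z_R=\{R<|x|<2R\}$ and $\beta_R=\|b\|_{L^2(Z_R)}$. Let $\kappa_n$ be $0$ if $K_0\neq\emptyset$, and the mean of $\psi_n$ on $Z_R$ otherwise. In both cases $\psi_n-\kappa_n$ satisfies \eqref{eq:poinc} on $Z_R$.

Let $\chi_R=\chi(\cdot/R)$ be a cut-off function equal to $1$ on $B_R$ and supported in $B_{2R}$. The fields $\nabla^\perp(\chi_R(\psi_n-\kappa_n))$ belong to $\V$. They converge in $H^1$ to some $\phi_R\in\J_1$ with
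$$\phi_R=b\ \text{ on }B_R,\qquad\|\phi_R\|_{L^2(Z_R)}\leqslant C\beta_R,\qquad\|\nabla\phi_R\|\leqslant C(\|\nabla b\|+\beta_R).$$
Therefore
$$\|b\|_{L^2(B_R)}^2\leqslant(b,\phi_R)+C\beta_R^2\leqslant C\big(1+\|b\|_{L^2(B_R)}+\beta_R^2\big).$$
Since $b\in L^{2,\infty}\cap L^4$, we have $\|b\|^2_{L^2(B_R)}=O(\log R)$. So $\beta_R$ is bounded along some sequence $R\to\infty$. Along this sequence $\phi_R$ is bounded in $\J_1$, and its weak limit is $b$.
\end{proof}

\subsection{Biot--Savart operator}

From now on, elements of $\E$, $\J_0$ and $\J_{-1}$ are regarded as linear forms on $\V$. We set $\mathscr G(x)=\frac1{2\pi}\log|x|$.

\begin{lemma}\label{lem:forms}
The forms $c_k$, and the forms $\phi\mapsto\int\rho\,\psi_\phi\dd x$ with $\rho\in\mathcal C_c^\infty(\R^2)$, belong to $\E+\J_0$.
\end{lemma}

\begin{proof}
Let $\bar\psi(\phi)$ be the mean of $\psi_\phi$ on the unit disk. By the Poincar\'e--Wirtinger inequality and \eqref{eq:poinc}, each of these forms differs from a multiple of $\bar\psi$ by a form that is bounded by $C\|\phi\|$, that is, by an element of $\J_0$. If $K_0\neq\emptyset$, the same argument gives $\bar\psi-c_0\in\J_0$, and $c_0=0$. If $K_0=\emptyset$, take $\chi$ as in Theorem~\ref{th:exterior}. The field $b_0=(1-\chi)\nabla^\perp\mathscr G$ belongs to $\E$, and its curl is in $\mathcal C_c^\infty$ and has integral $1$. Hence $\bar\psi+b_0\in\J_0$.
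\end{proof}

\begin{prop}\label{prop:split}
For every $r\in(0,r_0]$, the datum \eqref{eq:data} can be written $\ui=b+g$ with $b\in\E$, $g\in\J_{-1}$ and
\begin{equation}\label{eq:split}
\|b\|_{2,\infty}+r\|\nabla b\|+r^{-1}\|g\|_{\J_{-1}}\leqslant\cF\big(|\mu|(\F)+\|h\|\big).
\end{equation}
\end{prop}

\begin{proof}
An element $h$ of $\J_0$ has such a decomposition, with $b=e^{-r^2\A}h$. An element of $\E$ has one with $g=0$ and with its own norm on the right-hand side. It remains to treat $\mu$.

For $R>0$, let $\mathcal O=\{x\in B_R:\dist(x,\R^2\setminus\F)>r\}$. Let $m_y$ be the harmonic measure of $\mathcal O$ seen from $y$ if $y\in\mathcal O$, and let $m_y=\delta_y$ otherwise. The measure $m=\int m_y\dd\mu(y)$ is carried by $\R^2\setminus\mathcal O$, and its total variation is at most $|\mu|(\F)$. For $x\notin\overline{\mathcal O}$, the function $\mathscr G(x-\cdot)$ is harmonic near $\overline{\mathcal O}$. Hence $\mathscr G*(\mu-m)$ vanishes outside $\overline{\mathcal O}$.

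Let $\rho_r$ be a standard radial mollifier supported in $B(0,r/2)$. Then
$$b_R=\nabla^\perp\mathscr G*(\mu-m)*\rho_r$$
belongs to $\V$. It satisfies $\|b_R\|_{2,\infty}\leqslant C|\mu|(\F)$ and $\|\nabla b_R\|=\|(\mu-m)*\rho_r\|\leqslant Cr^{-1}|\mu|(\F)$. For $\phi\in\V$ and $\psi=\psi_\phi$,
$$-\int\psi\dd\mu-(b_R,\phi)=-\int(\psi-\psi*\rho_r)\dd\mu-\int\psi*\rho_r\dd m.$$
Convolution with $\rho_r$ preserves affine functions. So the embedding $H^2\subset L^\infty$ gives $|\psi-\psi*\rho_r|\leqslant Cr\|\nabla\phi\|$.

For fixed $\phi$ and large $R$, the function $\psi*\rho_r$ vanishes outside $B_R$. Every point of $B_R\setminus\mathcal O$ is within distance $r$ of some $K_k$. We assign to it the least such $k$, and call $\gamma_k$ the $m$-measure of the set of points with index $k$. Then $\sum|\gamma_k|\leqslant|\mu|(\F)$, and \eqref{eq:near} yields
$$\Big|-\int\psi\dd\mu-(b_R,\phi)+\sum_{k=1}^N\gamma_kc_k(\phi)\Big|\leqslant Cr|\mu|(\F)\|\nabla\phi\|.$$
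We let $R\to\infty$ along a sequence for which the $b_R$ converge weakly and the $\gamma_k$ converge. Finally, we decompose the forms $c_k$ by Lemma~\ref{lem:forms} and the first paragraph.
\end{proof}

\section{Evolution Stokes problem}\label{sec:stokes}

\subsection{The Stokes flow of a measure}

For a tensor field $F\in L^2$, let $\D F\in\J_{-1}$ be the form $\phi\mapsto(F,\nabla\phi)$. For $b\in\E$, we set $\A b=\D\nabla b$. Since $\|\nabla\phi\|=\|\A^{1/2}\phi\|$, we can write $\D F=\A^{1/2}f$ with $\|f\|\leqslant\|F\|$. By the spectral theorem,
\begin{equation}\label{eq:smooth}
t^{1/2}\|e^{-t\A}\D F\|+t\|\nabla e^{-t\A}\D F\|\leqslant C\|F\|,\qquad\Big\|\nabla\int_0^te^{-s\A}\D F\dd s\Big\|\leqslant\|F\|.
\end{equation}
The \emph{Stokes flow} of a datum $b+g\in\E+\J_{-1}$ is
\begin{equation}\label{eq:a}
a(t)=b+e^{-t\A}g-\int_0^te^{-s\A}\A b\dd s.
\end{equation}
It does not depend on the decomposition. Indeed, if $b+g=0$, then $b\in\J_1$ by Lemma~\ref{lem:E}, and \eqref{eq:a} vanishes. The function $a-b$ is smooth from $(0,\infty)$ into $\J_1$ and tends to $g$ in $\J_{-1}$ as $t\to0$. Moreover $\partial_ta+\A a=0$, so $\|\nabla a(t)\|$ is nonincreasing.

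Let $\sum_j\alpha_j\delta_{x_j}$ be the atomic part of $\mu$, where the points $x_j\in\F$ are distinct. We set
$$U_j(t,x)=U(t,x-x_j),\qquad\U=\sum_j\alpha_jU_j.$$
The series converges absolutely in $L^4$, because $\|U(t)\|_4=Ct^{-1/4}$.

\begin{prop}\label{prop:stokes}
The Stokes flow of \eqref{eq:data} satisfies
\begin{gather}
t^{1/4}\|a(t)\|_4+t^{1/2}\|\nabla a(t)\|+t\|\partial_ta(t)\|\leqslant\cF\big(|\mu|(\F)+\|h\|\big)\qquad(0<t\leqslant2),\label{eq:abound}\\
\lim_{t\to0}t^{1/4}\|a(t)-\U(t)\|_4=0.\label{eq:alimit}
\end{gather}
\end{prop}

\begin{proof}
We insert in \eqref{eq:a} the decomposition of Proposition~\ref{prop:split} with $r=r_0\sqrt{t/2}$. The spectral theorem and \eqref{eq:smooth} bound $\|a(t)-b\|$, $t^{1/2}\|\nabla a(t)\|$ and $t\|\partial_ta(t)\|$ by the right-hand side of \eqref{eq:abound}. The $L^4$ bound follows from \eqref{eq:lady}.

The Stokes flow of an element of $\E$ is bounded in $L^4$ near $t=0$. By \eqref{eq:abound} and the density of $\J_1$ in $\J_0$, we deduce that $t^{1/4}\|a(t)\|_4\to0$ for all data in $\E+\J_0$. By \eqref{eq:abound} again, it is enough to prove \eqref{eq:alimit} when $h=0$ and $\mu$ has compact support in $\F$.

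Let $\chi\in\mathcal C_c^\infty(\F)$ be equal to $1$ near this support, and set
$$\Psi(t)=\mathscr G*G(t)*\mu,\qquad\tilde a(t)=\nabla^\perp(\chi\Psi(t))\in\V.$$
The function $\Psi$ solves the heat equation, and it is smooth up to $t=0$ away from the support of $\mu$. Hence $f=(\partial_t-\Delta)\tilde a$ is bounded and has a fixed compact support. Also $\tilde a(t)$ has a limit $\tilde a(0)$ in $L^{3/2}$, hence in $\J_{-1}$, and $\curl\tilde a(0)-\mu\in\mathcal C_c^\infty$. By Lemma~\ref{lem:forms}, $a-\tilde a$ is the Stokes flow of an element of $\E+\J_0$, minus the term $\int_0^te^{-(t-s)\A}f\dd s$, which is bounded in $\J_1$. Moreover $\tilde a(t)-U(t)*\mu$ is bounded in $L^4$. Thus $t^{1/4}\|a(t)-U(t)*\mu\|_4\to0$.

Finally $U(t)*\mu-\U(t)=U(t)*\mu_c$, where $\mu_c$ has no atoms. By \eqref{eq:lady} and dominated convergence,
$$t\|U(t)*\mu_c\|_4^4\leqslant Ct\|G(t)*\mu_c\|^2\leqslant C\iint e^{-|x-y|^2/8t}\dd|\mu_c|(x)\dd|\mu_c|(y)\longrightarrow0.\qedhere$$
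\end{proof}

\subsection{Source terms}

Let $Q_t=(t/2,t)\times\R^2$. For $0<T\leqslant\infty$ we use the norms
$$[F]_{p,T}=\sup_{0<t\leqslant T}\|F\|_{L^p(Q_t)},\qquad\N{w}_T^2=\sup_{0<t\leqslant T}\Big(\|w(t)\|^2+\|\nabla w\|_{L^2(Q_t)}^2\Big).$$
By \eqref{eq:lady}, $[w]_{4,T}\leqslant C\N w_T$. The quantities $\N w_T$, $[w]_{4,T}$ and $[w\otimes w']_{2,T}$ are invariant under the NS scaling. We set
$$\Sol F(t)=\int_0^te^{-(t-s)\A}\D F(s)\dd s.$$

\begin{lemma}\label{lem:S}
For $t\leqslant T$ and $\phi\in\J_1$,
\begin{equation}\label{eq:S}
|(\Sol F(t),\phi)|\leqslant\|\nabla\phi\|\int_0^t\|F\|\dd s,\qquad\int_0^t\|F\|\dd s\leqslant Ct^{1/2}[F]_{2,T},\qquad\N{\Sol F}_T\leqslant C[F]_{2,T}.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from $\|\nabla e^{-s\A}\phi\|\leqslant\|\nabla\phi\|$. The second is the Cauchy--Schwarz inequality on dyadic intervals. For the third, split $F$ at time $t/4$. On $(t/2,t)$, the contribution of the earlier part is bounded by \eqref{eq:smooth} and the second inequality. That of the later part is bounded by the energy identity.
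\end{proof}

\begin{lemma}\label{lem:compact}
Let $T<\infty$, and let $w_n$ take values in a closed subspace $X$ of $L^2$, with $\N{w_n}_T$ bounded. Assume that for each $\phi$ in a dense subset of $X$, the functions $(w_n(\cdot),\phi)$ are equicontinuous for large $n$. Then a subsequence converges weakly in $L^2$ at every time, and strongly in $L^2((0,T)\times B_R)$ for every $R$.
\end{lemma}

\begin{proof}
Ascoli's theorem gives a subsequence with $w_n(t)\rightharpoonup w(t)$ for every $t$. For a mollifier $\rho_\delta$,
$$\|w_n-w\|_{L^2(B_R)}\leqslant\|(w_n-w)*\rho_\delta\|_{L^2(B_R)}+C\delta\|\nabla(w_n-w)\|.$$
The first term on the right is bounded and tends to $0$ at every time. This gives strong convergence on $(s,T)\times B_R$ for every $s>0$. On $(0,s)$ we use the bound in $L^\infty(0,T;L^2)$.
\end{proof}

\section{Navier--Stokes equations}\label{sec:NS}

\subsection{A priori estimate}

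Let $u$ be a solution, and let $\ell\in\E$ be such that $z=u-\ell$ takes values in $\J_0$. Then $\partial_tz+\A z=\D(u\otimes u)-\A\ell$ in $L^2_{\rm loc}((0,\infty);\J_{-1})$. Since $((u\cdot\nabla)z,z)=0$, we have $|(u\otimes u,\nabla z)|\leqslant\|\ell\|_4\|u\|_4\|\nabla z\|$. Using \eqref{eq:lady} and Young's inequality, we obtain
\begin{equation}\label{eq:energy}
\ddt\|z\|^2+\|\nabla z\|^2\leqslant C\big(\|\nabla\ell\|^2+\|\ell\|_4^4\big)\big(1+\|z\|^2\big).
\end{equation}
With this inequality, the classical Galerkin and uniqueness arguments \cite[Chap.~III, \S3]{Te} apply to data $\ell+h\in\E+\J_0$. They give a unique solution with $z\in\mathcal C([0,\infty);\J_0)$, and they use no regularity of the boundary.

Suppose that a Stokes flow satisfies $\|\nabla a(t)\|\leqslant Lt^{-1/2}$ on $(0,T]$. Then the derivative of $\|a(t)-a(T)\|^2$, which is $-2(\nabla a(t),\nabla a(t)-\nabla a(T))$, is at least $-4L^2/t$. Hence
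\begin{equation}\label{eq:alog}
\|a(t)-a(T)\|^2\leqslant4L^2\log(T/t)\qquad(0<t\leqslant T).
\end{equation}

\begin{lemma}\label{lem:mild}
If $u$ is an admissible solution, then its datum belongs to $\E+\J_{-1}$, and $u=a+v$ with $v=\Sol(u\otimes u)$.
\end{lemma}

\begin{proof}
Write $u=b+z$. Admissibility and \eqref{eq:energy} give $\int_t^1\|\nabla z\|^2\dd s=O(\log^2t)$. Summing over dyadic intervals, we see that $\|\nabla u\|$ and $\|u\|_4^2$ are integrable on $(0,1)$. So $\partial_tz\in L^1(0,1;\J_{-1})$, and $z(t)$ has a limit $g$ in $\J_{-1}$ as $t\to0$. Then $\ui=b+g$, and Duhamel's formula gives the result.
\end{proof}

\begin{prop}\label{prop:apriori}
There are absolute constants $C_0\geqslant3$ and $C$ with the following property. Let $u=a+v$ be an admissible solution, and assume that for some $T>0$ and $L\geqslant1$,
$$t^{1/4}\|a(t)\|_4+t^{1/2}\|\nabla a(t)\|\leqslant L\qquad(0<t\leqslant T).$$
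Then $\N v_{t_0}\leqslant CL^2$, where $t_0=T/(C_0L^4)$.
\end{prop}

\begin{proof}
\step{First} We derive two differential inequalities. Let $\ell=a(T)$ and $z=u-\ell$. We choose $C_0$ so that the right-hand side of \eqref{eq:energy} is at most $(1+\|z\|^2)/t_0$. On $(0,t_0]$, define
$$f=e^{1-t/t_0}\big(1+\|z\|^2\big)^{1/2},\qquad\mathcal D=\|\nabla z\|^2+\frac1{t_0},\qquad Y(t)=\int_0^tf\mathcal D^{1/2}\dd s.$$
Then $f\geqslant1$, and \eqref{eq:energy} gives
\begin{equation}\label{eq:f1}
\mathcal D\leqslant-(f^2)'.
\end{equation}
In particular $f$ is decreasing. By admissibility, $f(t)=o(|\log t|)$ as $t\to0$. Hence $Y$ is finite.

Since $\|\ell\|_4^2\leqslant t_0^{-1/2}$, we have $\|u\|_4^2\leqslant Cf\mathcal D^{1/2}$. Lemma~\ref{lem:mild} and the first inequality in \eqref{eq:S} then give $|(v,z)|\leqslant CY\mathcal D^{1/2}$. Now $\|z\|^2\leqslant\|z-v\|^2+2(v,z)$ and $z-v=a-a(T)$. Using \eqref{eq:alog} and $\log(T/t)\geqslant1$, we find an absolute constant $C_1\geqslant1$ such that
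\begin{equation}\label{eq:f2}
f^2\leqslant C_1L^2\log(T/t)+C_1Y\mathcal D^{1/2}\qquad\text{a.e. on }(0,t_0).
\end{equation}

\step{Second} We select a time before which $f$ varies slowly. Let $\kappa\in(0,1]$ be a constant to be fixed. The function $f(t)-\kappa\log(t_0/t)$ tends to $-\infty$ as $t\to0$, so it attains its maximum on $(0,t_0]$ at some time $t_1$. Set $f_1=f(t_1)$ and $I_k=(2^{-k-1}t_1,2^{-k}t_1)$ for $k\geqslant0$. On $\overline{I_k}$ we have
$$f_1\leqslant f\leqslant f_1+\kappa(k+1)\leqslant(k+2)f_1.$$
By \eqref{eq:f1}, $\int_{I_k}\mathcal D\dd s\leqslant2\kappa(k+2)^2f_1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Y}
Y(t_1)^2\leqslant\Big(\sum_{k\geqslant0}(k+2)^2f_1\big(2^{-k}t_1\kappa f_1\big)^{1/2}\Big)^2= C_2\kappa t_1f_1^3,
\end{equation}
where $C_2\geqslant1$ is absolute. We fix $\kappa=1/(4C_1C_2)$.

\step{Third} We claim that
\begin{equation}\label{eq:claim}
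f_1^2\leqslant2C_1L^2\log(2T/t_1).
\end{equation}
If not, the first term on the right of \eqref{eq:f2} is at most $f^2/2$ on $I_0$. Multiplying by $f$, we get $f_1^3\leqslant f^3\leqslant2C_1YY'$ on $I_0$. Integrating and using \eqref{eq:Y} gives
$$\tfrac12t_1f_1^3\leqslant C_1Y(t_1)^2\leqslant\tfrac14t_1f_1^3,$$
which is impossible.

With $s=\log(t_0/t_1)\geqslant0$, the choice of $t_1$ and \eqref{eq:claim} yield
$$f(t_0)\leqslant f_1-\kappa s\leqslant CL\big(\log(2C_0L^4)+s\big)^{1/2}-\kappa s\leqslant CL^2.$$
By \eqref{eq:alog}, $\|v(t_0)\|\leqslant CL^2$. Since $T$ may be replaced by any smaller time, this bound holds on $(0,t_0]$. In particular $f(t_0/2)\leqslant CL^2$. So \eqref{eq:f1} gives $\|\nabla z\|_{L^2(Q_{t_0})}\leqslant CL^2$, and the same bound follows for $\nabla v$. Decreasing $T$ once more completes the proof.
\end{proof}

By \eqref{eq:abound}, Proposition~\ref{prop:apriori} applies with $T=1$ and $L=\cF M$. Thus every admissible solution with datum \eqref{eq:data} satisfies \eqref{eq:main}.

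\subsection{Existence of a global solution}\label{sec:exist}

Let $a_n=a(\cdot+1/n)$. This is the Stokes flow of $a(1/n)\in\E$, and it satisfies \eqref{eq:abound} on $(0,1]$. Let $u_n=a_n+v_n$ be the classical solution with datum $a(1/n)$; it is admissible. By Proposition~\ref{prop:apriori}, $\N{v_n}_{t_*}$ is bounded. By \eqref{eq:energy} with $\ell=a_n(1)$, so is $\N{v_n}_T$ for every $T<\infty$. For $\phi\in\V$,
$$(v_n(t),\phi)=\int_0^t(u_n\otimes u_n-\nabla v_n,\nabla\phi)\dd s,$$
and $[u_n\otimes u_n-\nabla v_n]_{2,T}$ is bounded. By \eqref{eq:S}, these functions are equicontinuous and are $O(t^{1/2})$, uniformly in $n$.

Lemma~\ref{lem:compact} with $X=\J_0$ provides a limit $v$ with $\N v_T<\infty$ for every $T<\infty$. Since $a_n\to a$ in $L^2_{\rm loc}((0,\infty)\times\R^2)$, the field $u=a+v$ satisfies \eqref{eq:NS}. The equation gives $\partial_tv\in L^2_{\rm loc}((0,\infty);\J_{-1})$, so $v\in\mathcal C((0,\infty);\J_0)$. By \eqref{eq:alog}, $\|u(t)-u(1)\|=O(|\log t|^{1/2})$. Hence $u$ is an admissible solution.

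\subsection{Uniqueness}

We need two lemmas, which will also be used at large times.

\begin{lemma}\label{lem:limit}
Let $\alpha\in\R$ and $\sigma\in\{0,1\}$. Let $W_n$ be divergence-free fields and $H_n$ tensor fields on $(0,1]\times\R^2$, with $\N{W_n}_1+[H_n]_{2,1}$ bounded. Assume the following.
\begin{enumerate}
\item[(a)] For every divergence-free $\phi\in\mathcal C_c^\infty(\R^2\setminus\{0\})$ and all large $n$,
$$(W_n(t),\phi)=\int_0^t(H_n-\nabla W_n,\nabla\phi)\dd s\qquad(0<t\leqslant1).$$
\item[(b)] $H_n-\alpha(U\otimes W_n+W_n\otimes U)-\sigma W_n\otimes W_n\to0$ in $L^2_{\rm loc}((0,1]\times\R^2)$.
\end{enumerate}
Then $\|U\otimes W_n\|_{L^2(Q_1)}\to0$.
\end{lemma}

\begin{proof}
The test fields in (a) are dense among the divergence-free fields of $H^1(\R^2)$. Indeed, a stream function $\psi\in\mathcal C_c^\infty$ is the limit in $H^2$ of $\psi-\eta_\varepsilon(\psi-\psi(0))$. Here $\eta_\varepsilon=1$ for $|x|<\varepsilon^2$, $\eta_\varepsilon=0$ for $|x|>\varepsilon$, and $|\nabla^k\eta_\varepsilon|\leqslant C|x|^{-k}|\log\varepsilon|^{-1}$ for $k=1,2$.

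By (a) and Lemma~\ref{lem:compact}, every subsequence has a further subsequence that converges in $L^2((0,1)\times B_R)$, for all $R$, to some $W$ with $\N W_1<\infty$. By (b) and \eqref{eq:S}, $W$ satisfies the identity in (a) with the tensor
$$H=\alpha(U\otimes W+W\otimes U)+\sigma W\otimes W.$$
By density, the identity holds for all divergence-free $\phi\in H^1(\R^2)$. So $W=\Sol H$, where $\Sol$ now refers to the whole plane. Proposition~\ref{prop:liouville} gives $W=0$. Finally,
$$\|U\otimes W_n\|_{L^2(Q_1)}\leqslant C\|W_n\|_{L^2((1/2,1)\times B_R)}+C\|U\|_{L^4(Q_1\cap\{|x|>R\})}.$$
We let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $v=\Sol(v\otimes v+F)$ on $(0,T)$, with $\N v_T$ and $[F]_{2,T}$ finite. Assume that $\|F\|_{L^2(Q_t)}\to0$ as $t\to0$, or that $T=\infty$ and $\|F\|_{L^2(Q_t)}\to0$ as $t\to\infty$. Then $\|v(t)\|+\|\nabla v\|_{L^2(Q_t)}\to0$ in the same limit.
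\end{lemma}

\begin{proof}
The energy identity, and \eqref{eq:S} with $\phi=v(s)$, give
$$\frac{\rm d}{{\rm d}s}\|v\|^2+\|\nabla v\|^2\leqslant\|F\|^2,\qquad\|v(s)\|^4\leqslant Cs\|\nabla v(s)\|^2.$$
Fix an integer $k\geqslant1$ and let $\eta(t)=\int_{2^{-k-1}t}^t\|F\|^2\dd s$, so that $\eta(t)\to0$. Then
$$\int_{2^{-k-1}t}^{t/2}\|v(s)\|^4\frac{{\rm d}s}s\leqslant C(1+\eta(t)),$$
with $C$ independent of $k$. So $\|v(s)\|^4\leqslant C(1+\eta(t))/k$ at some time $s$ in this interval. Integrating from $s$ to $t$, we get
$$\limsup\Big(\|v(t)\|^2+\|\nabla v\|^2_{L^2(Q_t)}\Big)\leqslant Ck^{-1/2}.$$
It remains to let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Existence and \eqref{eq:main} have already been proved.

\step{First} We show that the interaction with the vortices is negligible. Let $\sigma\in\{0,1\}$ and $T_n\to0$. Suppose that on $(0,T_n]$
\begin{equation}\label{eq:wn}
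w_n=\Sol\big(\U\otimes w_n+w_n\otimes\U+\sigma w_n\otimes w_n+F_n\big),
\end{equation}
with $\N{w_n}_{T_n}$ bounded and $[F_n]_{2,T_n}\to0$. We claim that
\begin{equation}\label{eq:cores}
[\U\otimes w_n]_{2,T_n}\longrightarrow0.
\end{equation}
The norms $[U_j\otimes w_n]_{2,T_n}$ are bounded uniformly in $j$ and $n$, and $\sum|\alpha_j|<\infty$. So it suffices to prove that $\|U_j\otimes w_n\|_{L^2(Q_{t_n})}\to0$ for fixed $j$ and arbitrary $t_n\leqslant T_n$. Set
$$W_n(t,x)=\sqrt{t_n}\,w_n(t_nt,x_j+\sqrt{t_n}\,x).$$
Let $H_n$ be the tensor in \eqref{eq:wn}, composed with the same change of variables and multiplied by $t_n$. Since $x_j\in\F$, the rescaled domains eventually contain any given disk, so hypothesis (a) of Lemma~\ref{lem:limit} holds. The other atoms move to infinity. By dominated convergence in the series, the rescaled field $\U$ tends to $\alpha_jU$ in $L^4_{\rm loc}((0,1]\times\R^2)$. So (b) holds with $\alpha=\alpha_j$, and the claim follows.

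\step{Second} We show that every admissible solution $u=a+v$ satisfies
\begin{equation}\label{eq:rigid}
\lim_{T\to0}\N v_T=0,\qquad\lim_{T\to0}[u-\U]_{4,T}=0.
\end{equation}
Since $(U_j\cdot\nabla)U_j$ is a gradient, $\D(U_j\otimes U_j)=0$. So Lemma~\ref{lem:mild} gives
$$v=\Sol(\U\otimes v+v\otimes\U+v\otimes v+F),$$
where
$$F=u\otimes u-(\U+v)\otimes(\U+v)+\sum_{j\neq k}\alpha_j\alpha_kU_j\otimes U_k.$$
For $j\neq k$ we have $[U_j\otimes U_k]_{2,T}\to0$ as $T\to0$. Together with \eqref{eq:alimit}, \eqref{eq:main} and dominated convergence, this gives $[F]_{2,T}\to0$. The first step, with $\sigma=1$ and $w_n=v$, shows that $[\U\otimes v]_{2,T}\to0$. Lemma~\ref{lem:small} now gives the first limit in \eqref{eq:rigid}, and the second follows from \eqref{eq:alimit}. This completes the proof of assertion (1).

\step{Third} Let $u_1$ and $u_2$ be two admissible solutions. Their difference $w$ satisfies $w=\Sol(u_1\otimes w+w\otimes u_2)$, and $\N w_T<\infty$ for small $T$. Suppose that $\N w_T>0$ for all $T>0$. Take $T_n\to0$ and $w_n=w/\N w_{T_n}$. Then \eqref{eq:wn} holds with $\sigma=0$ and
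$$F_n=(u_1-\U)\otimes w_n+w_n\otimes(u_2-\U).$$
By \eqref{eq:rigid}, $[F_n]_{2,T_n}\to0$. Now \eqref{eq:S} and \eqref{eq:cores} give
$$1=\N{w_n}_{T_n}\leqslant C\big([\U\otimes w_n]_{2,T_n}+[F_n]_{2,T_n}\big)\longrightarrow0,$$
a contradiction. So $w$ vanishes near $t=0$. It vanishes at later times by uniqueness for data in $\E+\J_0$.

\step{Fourth} We prove (2) and (3). In (2), write $\ui_n=b_n+g_n$ as in Proposition~\ref{prop:split} with $r=r_0$. Along a subsequence, $b_n$ and $g_n$ converge weakly, and their limits form a decomposition of $\ui$. By \eqref{eq:a}, the Stokes flows $a_n(t)$ converge to $a(t)$ weakly in $H^1_{\rm loc}$, with bounds that are locally uniform in $t>0$. Hence $a_n\to a$ in $L^2_{\rm loc}((0,\infty)\times\R^2)$. The argument of Section~\ref{sec:exist} shows that a subsequence of the solutions converges to an admissible solution with datum $\ui$. By uniqueness, the whole sequence converges to $u$.

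In (3), $\tilde u(t_n+\cdot)$ is the admissible solution whose datum is the measure $\curl\tilde u(t_n)\dd x$. These measures are bounded and converge to $\ui$ on $\V$. By (2), $\tilde u(t_n+\cdot)\to u$, so $\tilde u=u$.
\end{proof}

\section{Large time behavior}\label{sec:large}

\subsection{Decay of the palinstrophy}\label{sec:bounded}

\begin{proof}[Proof of Theorem~\ref{th:decay}]
We write $\lambda=\lambda_\F$, and $\mathbf C$ for any constant bounded by $e^{\cF M^4}$. Given $t>0$, let $\tau=\min(t,t_*)$ and $I=(t-\tau/2,t)$.

\step{First} We estimate $\partial_tu$. By Poincar\'e's inequality, \eqref{eq:abound}, \eqref{eq:alog} and \eqref{eq:main}, we have $\|u(t_*/2)\|\leqslant\cF M^2$. The energy identity gives $\|u(t)\|\leqslant\cF M^2e^{-\lambda t}$ for $t\geqslant t_*/2$. Using this when $t>t_*$, and \eqref{eq:main} and \eqref{eq:abound} when $t\leqslant t_*$, we get
\begin{equation}\label{eq:I}
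\int_I\|\nabla u\|^2\dd s\leqslant\cF M^4,\qquad\int_I\|\A^{-1/2}\partial_tu\|^2\dd s\leqslant2\int_I\big(\|\nabla u\|^2+\|u\|_4^4\big)\dd s\leqslant\mathbf Ce^{-2\lambda t}.
\end{equation}
The difference quotient $w=(u(\cdot+\eta)-u)/\eta$ satisfies
$$\frac{\rm d}{{\rm d}s}\|w\|^2+\|\nabla w\|^2\leqslant C\|\nabla u\|^2\|w\|^2.$$
Let $\zeta(s)=s-t+\tau/2$. Since $2\zeta\|w\|^2\leqslant\zeta^2\|\nabla w\|^2+\|\A^{-1/2}w\|^2$, we have on $I$
$$\frac{\rm d}{{\rm d}s}\big(\zeta^2\|w\|^2\big)\leqslant C\|\nabla u\|^2\zeta^2\|w\|^2+\|\A^{-1/2}w\|^2.$$
We apply Gr\"onwall's inequality, let $\eta\to0$ and use \eqref{eq:I}. This shows that $u$ is locally Lipschitz with values in $\J_0$, and that $\|\partial_tu(t)\|\leqslant\mathbf C\tau^{-1}e^{-\lambda t}$ for a.e. $t$.

\step{Second} We estimate the enstrophy. For $t\leqslant t_*$, testing the equation of $v$ against $v$ gives
$$\|\nabla v\|^2\leqslant2\|\partial_tv\|\|v\|+C\|a\|_4^4(1+\|v\|^2)\leqslant\mathbf C/t.$$
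For $t>t_*$ we use $\|\nabla u\|^2\leqslant\|\partial_tu\|\|u\|$. In both cases,
$$\|\omega(t)\|=\|\nabla u(t)\|\leqslant\mathbf C\tau^{-1/2}e^{-\lambda t},\qquad\|u(t)\|_4\leqslant\mathbf C\tau^{-1/4}.$$

\step{Third} We bound $u(t)$ in $L^\infty$. Let $x\in\F$, $r=\min(\dist(x,\partial\F),r_0\sqrt\tau)$ and $B=B(x,r)$. In $B$, the field $u(t)$ solves the steady Stokes system with source $-\partial_tu-(u\cdot\nabla)u$. The interior $W^{2,4/3}$ estimate \cite[Section~IV.4]{Ga}, Sobolev's embedding and scaling give
$$|u(t,x)|\leqslant C\big(r^{-1}\|u\|_{L^2(B)}+\|\nabla u\|+r\|\partial_tu\|+r^{1/2}\|u\|_4\|\nabla u\|\big).$$
If $r=\dist(x,\partial\F)$, we apply \eqref{eq:poinc} at a nearest boundary point and get $r^{-1}\|u\|_{L^2(B)}\leqslant C\|\nabla u\|$. Otherwise, $r^{-1}\|u\|_{L^2(B)}\leqslant\cF\tau^{-1/4}\|u\|_4$. Hence $\|u(t)\|_\infty\leqslant\mathbf C\tau^{-1/2}$, and
$$\|\A u(t)\|\leqslant\|\partial_tu\|+\|u\|_\infty\|\nabla u\|\leqslant\mathbf C\tau^{-1}e^{-\lambda t}.$$
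This proves \eqref{eq:decay} for a.e. $t$, and for every $t$ by weak lower semicontinuity. If the boundary is of class $\mathcal C^{1,1}$, then $\|u\|_{H^2(\F)}\leqslant\cF\|\A u\|$ by \cite{AG}, which gives the bound on $\nabla\omega$.

\step{Fourth} We show that the rate is optimal. Let $\mu=0$ and $h=\varepsilon\phi_1$, where $\phi_1$ is a normalized first eigenfunction of $\A$. Then $\|u(t)\|\leqslant\varepsilon e^{-\lambda t}$. The energy identity on unit intervals gives $\int_0^\infty\|\nabla u\|\dd t\leqslant\cF\varepsilon$. Moreover,
$$\Big|\ddt e^{\lambda t}(u,\phi_1)\Big|=e^{\lambda t}|(u\otimes u,\nabla\phi_1)|\leqslant\cF\varepsilon\|\nabla u\|.$$
So $(u(t),\phi_1)\geqslant\frac\varepsilon2e^{-\lambda t}$ for all $t$ if $\varepsilon$ is small. Each of the norms in the theorem is at least a constant times $\|u(t)\|$.
\end{proof}

\subsection{Exterior domains}

\begin{proof}[Proof of Theorem~\ref{th:exterior}]
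Let $\tilde a(t)=\alpha(1-\chi)U(1+t)$. It belongs to $\E$ and its curl is integrable, so the datum has the form \eqref{eq:data}.

\step{First} We estimate the Stokes flow for all times. The field $(\partial_t-\Delta)\tilde a$ is azimuthal, rotation-invariant, supported in a fixed annulus, and of size $O((1+t)^{-1})$. So it is equal to $\nabla^\perp\theta$, where $\theta$ has the same size and is supported in a fixed disk. As a form on $\V$, it is therefore $\D F$ for some $F\in L^2((0,\infty)\times\R^2)$.

Thus $q=a-\tilde a=e^{-t\A}h-\Sol F$. By the energy identity, $q$ is bounded in $\J_0$ and $\nabla q\in L^2((0,\infty)\times\R^2)$. Also $\|q(t)\|\to0$ as $t\to\infty$. To see this, approximate $F$ by a source with bounded support in time, and note that $e^{-t\A}\to0$ strongly because $\A$ is injective.

We have $\|\nabla\tilde a(t)\|\leqslant C(1+t)^{-1/2}$. Since $\|\nabla a\|$ is nonincreasing, it follows that $t\|\nabla a(t)\|^2\leqslant2\|\nabla a\|^2_{L^2(Q_t)}\leqslant C$. With \eqref{eq:lady} we obtain
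\begin{equation}\label{eq:ext}
\sup_{t>0}\big(t^{1/4}\|a(t)\|_4+t^{1/2}\|\nabla a(t)\|\big)<\infty,\qquad\lim_{t\to\infty}t^{1/4}\|a(t)-\alpha U(t)\|_4=0.
\end{equation}

\step{Second} By \eqref{eq:ext}, Proposition~\ref{prop:apriori} applies for every $T$ with the same $L$. So $\N v_\infty<\infty$. We have $v=\Sol H$ with $H=u\otimes u-\alpha^2U\otimes U$. Given $t_n\to\infty$, set
$$W_n(t,x)=\sqrt{t_n}\,v(t_nt,\sqrt{t_n}\,x),\qquad H_n(t,x)=t_nH(t_nt,\sqrt{t_n}\,x).$$
The rescaled holes shrink to the origin, so hypothesis (a) of Lemma~\ref{lem:limit} holds. Hypothesis (b), with $\sigma=1$, follows from \eqref{eq:ext}. Hence $\|U\otimes v\|_{L^2(Q_t)}\to0$ as $t\to\infty$. By \eqref{eq:ext} again, $\|H-v\otimes v\|_{L^2(Q_t)}\to0$. Lemma~\ref{lem:small} gives $\|v(t)\|\to0$, and $u-\tilde a=v+q$.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

The boundary enters the proof of Theorem~\ref{th:main} only through Section~\ref{sec:operator}, and only by way of the connectedness and the finite number of the holes. Three questions are left open.

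First, we prove uniqueness among solutions with bounded vorticity mass, but we do not prove that $\|\omega(t)\|_1$ stays bounded for our solution when $h=0$. This is known in the plane \cite{GMO} and in the half-plane \cite{TWW}. It is natural to expect it for smooth boundaries, though not for arbitrary ones. Second, we do not treat domains with infinitely many holes. Third, we do not know whether $|\log t|$ is the exact threshold for uniqueness.

\appendix
\section{A Liouville theorem in the plane}\label{app}

Here $\F=\R^2$. We use the following result of Gallay and Wayne \cite[Proposition~1.3]{GW}. \emph{Let $\omega\in\mathcal C((0,T);L^1\cap L^\infty)$ solve the vorticity equation in the plane. If $\omega(t)$ is bounded in $L^1$ and converges weakly to $\alpha\delta_0$ as $t\to0$, then $\omega=\alpha G$.}

\begin{prop}\label{prop:liouville}
Let $\alpha\in\R$ and $\sigma\in\{0,1\}$. Assume that $\N W_1<\infty$ and that $W=\Sol H$ on $(0,1]$, where
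$$H=\alpha(U\otimes W+W\otimes U)+\sigma W\otimes W.$$
Then $W=0$.
\end{prop}

\begin{proof}
\step{First} We prove bounds in $L^1$. On $[1/4,1]$, the field $W$ is a finite-energy solution of the planar Stokes or NS system, perturbed by linear terms whose coefficients are bounded with all their derivatives. The classical $H^k$ estimates bound $W(1)$ in terms of $\alpha$ and $\N W_1$. By scale invariance, $W$ is smooth and
\begin{equation}\label{eq:Hk}
\|\nabla^kW(t)\|+t^{1/2}\|\nabla^kW(t)\|_\infty\leqslant C_kt^{-k/2}\qquad(k\geqslant0).
\end{equation}
The operator $e^{-t\A}\D$ is the convolution with $t^{-3/2}\mathcal K(x/\sqrt t)$, where the Oseen kernel $\mathcal K$ and its gradient are integrable. On every $L^p$, $1\leqslant p\leqslant\infty$, this operator and its gradient therefore have norms at most $Ct^{-1/2}$ and $Ct^{-1}$. H\"older's inequality and $W=\Sol H$ now give, in turn,
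$$\|H(t)\|_{4/3}\leqslant Ct^{-1/4},\quad\|W(t)\|_{4/3}\leqslant Ct^{1/4},\quad\|H(t)\|_1\leqslant C,\quad\|W(t)\|_1\leqslant Ct^{1/2}.$$
By the Gagliardo--Nirenberg inequality, $\|\nabla W\|_{4/3}\leqslant C\|W\|_1^{1/2}\|\nabla^2W\|^{1/2}\leqslant Ct^{-1/4}$. Hence
$$\|\nabla H\|_1\leqslant C\big(\|\nabla U\|\|W\|+\|U\|_4\|\nabla W\|_{4/3}+\|W\|\|\nabla W\|\big)\leqslant Ct^{-1/2},$$
and
\begin{equation}\label{eq:L1}
\|\nabla W(t)\|_1\leqslant\frac Ct\int_0^{t/2}\|H\|_1\dd s+C\int_{t/2}^t(t-s)^{-1/2}\|\nabla H\|_1\dd s\leqslant C.
\end{equation}
The same splitting shows that $\nabla W\in\mathcal C((0,1];L^1)$.

Let $\Omega=\curl W$. It is bounded in $L^1$ and has integral zero. It converges weakly to $0$ as $t\to0$, because $\|W(t)\|_1\to0$. Moreover $W=\nabla^\perp\mathscr G*\Omega$. If $\sigma=1$, the result of Gallay and Wayne applies to $\omega=\alpha G+\Omega$ and gives $W=0$. From now on $\sigma=0$, so that
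\begin{equation}\label{eq:lin}
\partial_t\Omega-\Delta\Omega+\alpha U\cdot\nabla\Omega=-\alpha W\cdot\nabla G.
\end{equation}

\step{Second} We prove Gaussian decay. Since $|x||U|\leqslant C$ and $|x||\nabla U|\leqslant Ct^{-1/2}$, the first step gives $\||x|H\|_1\leqslant Ct^{1/2}$ and $\||x|\nabla H\|_1\leqslant C$. We have
$$\Omega(t)=-\int_0^te^{(t-s)\Delta}\curl(\nabla\cdot H)\dd s,\qquad\||x|\nabla^ke^{s\Delta}F\|_1\leqslant Cs^{-k/2}\big(\||x|F\|_1+s^{1/2}\|F\|_1\big).$$
Splitting the integral as in \eqref{eq:L1}, we obtain
\begin{equation}\label{eq:moment}
\||x|\Omega(t)\|_1\leqslant Ct^{1/2}.
\end{equation}

Let $\xi=x/\sqrt t$ and $\overline\Omega=\Lambda t^{-1}e^{-|\xi|^2/5}$. Then $U\cdot\nabla\overline\Omega=0$ and
$$(\partial_t-\Delta)\overline\Omega=\frac{|\xi|^2-5}{25t}\,\overline\Omega.$$
By \eqref{eq:Hk}, $|\Omega|\leqslant C/t$ and $|W\cdot\nabla G|\leqslant Ct^{-2}|\xi|e^{-|\xi|^2/4}$. So for large $\Lambda$ we have $\overline\Omega>|\Omega|$ where $|\xi|\leqslant3$, and $(\partial_t-\Delta)\overline\Omega\geqslant|\alpha W\cdot\nabla G|$ where $|\xi|\geqslant3$. Therefore $\theta=(|\Omega|-\overline\Omega)_+$ vanishes for $|\xi|\leqslant3$ and satisfies $\partial_t\theta-\Delta\theta+\alpha U\cdot\nabla\theta\leqslant0$ in the sense of distributions.

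We test this inequality against radial truncations of $|x|$. The transport term vanishes, and we get
$$\ddt\int|x|\theta\dd x\leqslant\int\frac\theta{|x|}\dd x\leqslant\frac1{9t}\int|x|\theta\dd x.$$
So $t^{-1/9}\int|x|\theta\dd x$ is nonincreasing. By \eqref{eq:moment} it tends to $0$ with $t$. Hence $\theta=0$, that is, $|\Omega|\leqslant\overline\Omega$. By interpolation with \eqref{eq:Hk}, $|\nabla^k\Omega|\leqslant Ct^{-1-k/2}e^{-|\xi|^2/6}$ for $k\leqslant2$.

\step{Third} We conclude with the weighted identity of \cite{GW}. By the second step, $\mathcal N(t)=\int\Omega^2/G\dd x$ is bounded on $(0,1]$, and the following integrations by parts are justified. We multiply \eqref{eq:lin} by $\Omega/G$ and integrate. The term $U\cdot\nabla\Omega$ does not contribute, because $G$ is radial. The right-hand side contributes a multiple of
$$\int(x\cdot W)\,\Omega\dd x=\frac1{2\pi}\iint\frac{x\cdot(x-y)^\perp}{|x-y|^2}\,\Omega(x)\Omega(y)\dd x\dd y,$$
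which vanishes because the kernel is antisymmetric. Since $\int\Omega\dd x=0$, the Poincar\'e inequality for the Gaussian measure $G\dd x$, of variance $2t$, gives
$$\mathcal N'(t)=-2\int|\nabla(\Omega/G)|^2G\dd x\leqslant-\frac{\mathcal N(t)}t.$$
Thus $t\mathcal N(t)$ is nonincreasing and tends to $0$ with $t$. So $\Omega=0$, and $W=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} K. Abe, \emph{The vorticity equations in a half plane with measures as initial data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021); arXiv:1904.03809.

\bibitem{AG} C. Amrouche and V. Girault, \emph{On the existence and regularity of the solution of Stokes problem in arbitrary dimension}, Proc. Japan Acad. Ser. A 67 (1991), 171--175.

\bibitem{Co} G.-H. Cottet, \emph{\'Equations de Navier--Stokes dans le plan avec tourbillon initial mesure}, C. R. Acad. Sci. Paris S\'er. I 303 (1986), 105--108.

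\bibitem{DG} A.-L. Dalibard and Th. Gallay, \emph{Viscous evolution of a point vortex in a half-plane}, arXiv:2603.21796.

\bibitem{FS} C. Foias and J.-C. Saut, \emph{Linearization and normal form of the Navier--Stokes equations with potential forces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987), 1--47.

\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GG} I. Gallagher and Th. Gallay, \emph{Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity}, Math. Ann. 332 (2005), 287--327.

\bibitem{GM} Th. Gallay and Y. Maekawa, \emph{Long-time asymptotics for two-dimensional exterior flows with small circulation at infinity}, Anal. PDE 6 (2013), 973--991.

\bibitem{GW} Th. Gallay and C. E. Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. 255 (2005), 97--129.

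\bibitem{GMO} Y. Giga, T. Miyakawa and H. Osada, \emph{Two-dimensional Navier--Stokes flow with measures as initial vorticity}, Arch. Rational Mech. Anal. 104 (1988), 223--250.

\bibitem{IKL} D. Iftimie, G. Karch and C. Lacave, \emph{Asymptotics of solutions to the Navier--Stokes system in exterior domains}, J. London Math. Soc. 90 (2014), 785--806.

\bibitem{KY} H. Kozono and M. Yamazaki, \emph{Local and global unique solvability of the Navier--Stokes exterior problem with Cauchy data in the space $L^{n,\infty}$}, Houston J. Math. 21 (1995), 755--799.

\bibitem{LM} J. Lequeurre and A. Munnier, \emph{Vorticity and stream function formulations for the 2D Navier--Stokes equations in a bounded domain}, J. Math. Fluid Mech. 22 (2020); arXiv:1810.04222.

\bibitem{MRR} D. S. McCormick, J. C. Robinson and J. L. Rodrigo, \emph{Generalised Gagliardo--Nirenberg inequalities using weak Lebesgue spaces and BMO}, Milan J. Math. 81 (2013), 265--289.

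\bibitem{MY} T. Miyakawa and M. Yamada, \emph{Planar Navier--Stokes flows in a bounded domain with measures as initial vorticities}, Hiroshima Math. J. 22 (1992), 401--420.

\bibitem{Sch} M. E. Schonbek, \emph{$L^2$ decay for weak solutions of the Navier--Stokes equations}, Arch. Rational Mech. Anal. 88 (1985), 209--222.

\bibitem{TWW} Z. Tan, Y. Wang and Y. Wu, \emph{Global well-posedness for the no-slip Navier--Stokes equations in a half-plane with measure-valued initial vorticity}, arXiv:2612.40261.

\bibitem{Te} R. Temam, \emph{Navier--Stokes Equations: Theory and Numerical Analysis}, North-Holland, 1977.

\bibitem{WYZ} C. Wang, J. Yue and Z. Zhang, \emph{The Navier--Stokes equations in $\mathbb R^2_+$ with point vortex initial data: construction of the solution}, arXiv:2604.05765.

\end{thebibliography}

\end{document}
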